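\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[The square of Chac\'on's transformation]{The Cartesian square of Chac\'on's transformation is not loosely Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $T$ is a weakly mixing rank-one transformation with bounded cuts and bounded spacers, then $T\times T$ is not loosely Bernoulli. In particular, the Cartesian square of Chac\'on's transformation is not Kakutani equivalent to an irrational rotation. We obtain the same conclusion for $T\times T^{-1}$, and for ergodic products of two commensurable bounded transformations with trivial centralizers.
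\end{abstract}

\maketitle

\section{Introduction}

Two ergodic transformations are Kakutani equivalent if they induce isomorphic transformations on some sets of positive measure. The simplest class, that of the irrational rotations, consists of the zero-entropy loosely Bernoulli transformations of Feldman \cite{Fel76} and Katok \cite{Ka77}. It contains every rank-one transformation and is closed under factors and ergodic finite extensions \cite{ORW82}. Its behavior under products is much less well understood. In \cite{ORW82}, Ornstein, Rudolph and Weiss built a rank-one transformation whose Cartesian square is not loosely Bernoulli, and Ratner \cite{Ra79} proved that the square of the horocycle flow is not loosely Bernoulli. On the other hand, Katok found a weakly mixing rank-one transformation whose square is loosely Bernoulli (see \cite{Ge81}), and Gerber \cite{Ge81} found a mixing zero-entropy transformation with this property. Ratner's approach has since been developed for products of Kochergin flows \cite{KaWe19}, for unipotent flows \cite{KVW21}, and, in the work closest to ours, for a product of two staircase transformations by Kanigowski and de la Rue \cite{KaRu21}.

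These rank-one examples have unbounded parameters. Bounded constructions, of which Chac\'on's transformation is the model, are well understood in other respects. Del Junco \cite{dJ78} showed that Chac\'on's transformation has trivial centralizer, and del Junco, Rahe and Swanson \cite{dJRS80} showed that it has minimal self-joinings. These theorems were extended to classes of bounded constructions by Gao and Hill \cite{GaHi16} and by Ryzhikov \cite{Ry12}. Gaebler, Kastner, Silva, Xu and Zhou \cite{GKSXZ} carried del Junco's argument to infinite measure. That argument compares two names position by position and uses the fact that one misplaced spacer destroys the agreement. Kakutani equivalence allows a small proportion of the letters to be deleted, so misplaced spacers can be repaired. Whether the square of Chac\'on's transformation is loosely Bernoulli is an old question which, to our knowledge, has not been answered; see \cite{Fer97,KaRu21} for background.

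In this paper we answer the question in the negative. More generally, we show that \emph{no weakly mixing bounded rank-one transformation has a loosely Bernoulli square}. This includes the rigid ones. We also treat the product of such a transformation with its inverse, and products of commensurable bounded transformations with trivial centralizers.

Ratner's method needs orbits that stay apart for a long time once they have separated. Here the displacement between the two coordinates behaves like a recurrent random walk that takes one step at each scale, and we use a different argument. We view a matching of two orbits as an attempt to steer the difference $Z$ of their displacements to a multiple of a large integer. The digits of $Z$, and of a companion sum, determine scales at which $Z$ is forced to fluctuate whatever the matching does. These fluctuations in turn scramble much lower digits. Roughly, a density $\eta$ of forced fluctuations produces a density of at least $\eta^{3/4}$ at the lower scales. The obstruction therefore passes from the largest scales to the smallest without loss. The picture of a steered walk comes from the work of Gurel-Gurevich, Peres and Zeitouni \cite{GPZ14}, and one step is modeled on Burkholder's weak type inequality \cite{Bu66}. The expression of spacer counts as sums over odometer digits is well known; see \cite{JPRR15}. We prove all the estimates that we need.

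Section~\ref{S:rank1} fixes notation and defines synchronous pairs of transformations. Section~\ref{S:ex} shows that the pairs of interest are synchronous. Section~\ref{S:prelim} studies spacer counts, and Proposition~\ref{forced} produces the forced fluctuations. The main result is Theorem~\ref{main}, and the statement about squares is Corollary~\ref{square}. Section~\ref{S:inv} deals with inverses and higher powers.

\section{Rank-One Systems and Matchings of Names}\label{S:rank1}

\subsection{Notations}
Transformations are invertible and preserve a Lebesgue probability measure, and null sets are ignored. For $t\in\R$, $\|t\|$ is the distance from $t$ to $\Z$. An interval $J\subset\R$ has length $|J|$, and $\av{f}{J}=|J|^{-1}\int_Jf$. The letters of a finite word are numbered from $0$, and the letter in position $a$ occupies the interval $[a,a+1)$.

\subsection{Bounded Rank-One Transformations}
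We use cutting and stacking, as in \cite{Fer97,GKSXZ}. Column $0$ has the single level $B_0$. Column $n$, with base $B_n$ and height $h_n$, is cut into $r_n\geq2$ subcolumns of equal width. Then $s_n(i)\geq0$ spacers are put on the $i$th subcolumn, $0\leq i<r_n$, and the subcolumns are stacked in order. Spacers on the last subcolumn are allowed. The construction is \emph{bounded} if there is $R$ with $r_n\leq R$ and $s_n(i)\leq R$ for all $n,i$. A bounded transformation always comes with a fixed bounded construction.

Put $q_n=r_0\cdots r_{n-1}$. The sequence $h_n/q_n$ is nondecreasing, with increments at most $R/q_n$, so it has a finite limit $1/\alpha$. For the normalized measure $\mu$ we get
\begin{equation}\label{basic}
\mu(B_n)=\alpha/q_n,\qquad 0\leq q_n-\alpha h_n\leq 2R,\qquad 2h_n\leq h_{n+1}\leq2R^2h_n .
\end{equation}
As in \cite{GKSXZ}, two constructions are \emph{commensurable} if they have the same sequences $(r_n)$ and $(h_n)$. They then have the same $q_n$ and $\alpha$.

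\subsection{Rank-One Words}
The rank-one words are
\[w_0=0,\qquad w_{n+1}=w_n1^{s_n(0)}w_n1^{s_n(1)}\cdots w_n1^{s_n(r_n-1)}.\]
Thus $w_n$ has length $h_n$ and contains $q_n$ zeros. For $n'\geq n$, the copies of $w_n$ that this recursion places in $w_{n'}$ are its \emph{$n$-blocks}. The \emph{name} of a point $x$ has $0$ in position $a\in\Z$ if $T^ax\in B_0$, and $1$ otherwise. The $n$-blocks of $x$ are the intervals $[b,b+h_n]$ with $T^bx\in B_n$. Consecutive $n$-blocks are separated by a possibly empty run of 1s, which we call a \emph{gap}. The $n$-blocks are \emph{evenly spaced} in $w_{n'}$ if all the gaps between them have the same length.

\begin{defn}\label{sync}
Two commensurable bounded transformations are \emph{synchronous} if there are integers $\ell\geq1$ and $1\leq n_1<n_2<\cdots$, with $n_{i+1}\geq n_i+\ell$, such that in both constructions, for every $i$,
\begin{enumerate}
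\item the $n_i$-blocks are not evenly spaced in $w_{n_i+\ell}$;
\item the $(n_i+\ell)$-blocks are evenly spaced in $w_{n_{i+1}}$.
\end{enumerate}
\end{defn}

Condition (2) is vacuous when $n_{i+1}=n_i+\ell$.

\subsection{Loosely Bernoulli Transformations}
For words $v,v'$ of length $N$, put $\bar f(v,v')=1-M/N$, where $M$ is the greatest length of a common subsequence. An ergodic transformation of zero entropy is \emph{loosely Bernoulli} if, for every finite partition $P$, every $\varepsilon>0$ and all large $N$, there is a set of measure greater than $1-\varepsilon$ any two points of which have $P$-names of length $N$ at $\bar f$-distance at most $\varepsilon$. On a nonatomic space this is the same as being Kakutani equivalent to an irrational rotation \cite{Ka77,ORW82}. Rank-one transformations and their products have zero entropy.

It is convenient to replace a matching by a map that is almost an isometry at every scale. For $0<\delta<1$, a \emph{$\delta$-clock} is a piecewise linear increasing homeomorphism $\pi$ of $[0,N]$ with $|\pi'-1|\leq\delta$. The replacement is made by the usual maximal function argument.

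\begin{lem}\label{clock}
If $v,v'$ have length $N$ and $\bar f(v,v')\leq\delta/64$, then there is a $\delta$-clock $\pi$ such that, for at least $N/2$ integers $a$, $\pi$ translates $[a,a+1]$ onto an interval $[a',a'+1]$ with $a'\in\Z$ and $v(a)=v'(a')$.
\end{lem}

\begin{proof}
Let $a_1<\dots<a_M$ and $a'_1<\dots<a'_M$ be the positions of a longest common subsequence. Put $a_0=a'_0=-1$ and $a_{M+1}=a'_{M+1}=N$. For $l<l'$ let
\[e(l,l')=(a_{l'}-a_l)+(a'_{l'}-a'_l)-2(l'-l),\]
the number of unmatched letters between these indices. Then $e(0,M+1)\leq\delta N/32$. Call $[l,l']$ heavy if $e(l,l')>\delta(l'-l)/2$. A heavy interval contains fewer than $4e(l,l')/\delta$ integers. A minimal family of heavy intervals covering the union of all of them has multiplicity at most two, so this union contains at most $N/4$ integers. Hence at least $N/2$ indices in $[1,M]$ lie in no heavy interval.

For these indices let $\pi$ translate $[a_l,a_l+1]$ onto $[a'_l,a'_l+1]$. Set $\pi(0)=0$ and $\pi(N)=N$, and interpolate linearly. Let $l<l'$ be consecutive among the chosen indices together with $0$ and $M+1$, so that $[l,l']$ is not heavy. If $l'=l+1$, then $e(l,l')=0$ and there is nothing to interpolate. Otherwise the two intervals to be paired have lengths between $l'-l-1$ and $(1+\delta)(l'-l-1)$.
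\end{proof}

\section{Examples}\label{S:ex}

Chac\'on's transformation is given by $w_{n+1}=w_nw_n1w_n$. It is weakly mixing, and it is synchronous with itself with $\ell=1$ and $n_i=i$. For the two-cut version $w_{n+1}=w_nw_n1$ of \cite{Ch69}, take $\ell=2$ and $n_i=2i$. Condition (2) of Definition~\ref{sync} lets us include rigid examples as well.

\begin{lem}\label{self}
Every weakly mixing bounded transformation is synchronous with itself.
\end{lem}

\begin{proof}
Call $n$ regular if the $n$-blocks are evenly spaced in $w_{n+2}$. If $n,n+1,\dots,n'$ are regular, then the $n$-blocks are evenly spaced in $w_{n'+2}$. Indeed, suppose that they start at the multiples of $a$ in $w_{n+2}$. By downward induction on $n$, the $(n+1)$-blocks are evenly spaced in $w_{n'+2}$. They must then start at the multiples of $r_na$, which gives the assertion.

If all large $n$ were regular, some $B_n$ would have a constant return time greater than $1$, contradicting weak mixing. So we may take $\ell=2$, let $n_1\geq1$ be irregular, and let $n_{i+1}$ be the least irregular integer that is at least $n_i+2$.
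\end{proof}

The next lemma uses the easy half of the description of trivial centralizers in \cite{GaHi16}.

\begin{lem}\label{trivial}
Two commensurable bounded transformations with trivial centralizers are synchronous.
\end{lem}

\begin{proof}
Suppose that in one of the constructions, for every $\ell$ there is $n$ such that the $n$-blocks are evenly spaced in $w_{n+2\ell}$. The $(n+\ell)$-blocks of $w_{n+2\ell}$ then start at the multiples of some $a\geq2^\ell$, and every level $E$ of column $n+\ell$ satisfies $\mu(T^aE\triangle E)\leq2^{1-\ell}\mu(E)$. So $T$ is rigid, and its centralizer is uncountable \cite{Ki86}.

Hence there is $\ell$ such that, in both constructions and for all $n$, the $n$-blocks are not evenly spaced in $w_{n+\ell}$. Take $n_i=i\ell$.
\end{proof}

\section{Preliminaries}\label{S:prelim}

Throughout Sections~\ref{S:prelim} and~\ref{S:main}, $T$ and $S$ are synchronous transformations of $X$ and $Y$, with a common bound $R$. The letters $c,C$ denote positive constants that depend only on the two constructions and the data in Definition~\ref{sync}. They may change from line to line. Note that $q_{n_i}\geq2^i$ and $q_{n_{i+1}}\geq2q_{n_i}$.

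We begin with facts that hold for either construction. Each $w_n$ is a prefix of $w_{n+1}$, so these words have an infinite limit. For $t\geq0$, let $\psi(t)$ be the length of the part of $[0,t]$ occupied by zeros of the limit word, minus $\alpha t$. Then $\psi$ is $1$-Lipschitz, $|\psi(h_n)|\leq2R$, and
\begin{equation}\label{add}
\psi(b+u)=\psi(b)+\psi(u)\quad\text{if an $n$-block starts at $b$ and }0\leq u\leq h_n.
\end{equation}

\begin{lem}\label{size}
Let $k\geq1$ and $k^*=n_k+\lceil\sqrt k\rceil$.
\begin{enumerate}
\item We have $|\psi|\leq Ck$ on $[0,h_{k^*}]$, and every run of 1s in $w_{k^*}$ has length at most $Ck$.
\item There is $\kappa_k\in\R$ such that $\av{|\psi-\kappa_k|^4}{J}\leq Ck^2$ for every interval $J\subset[0,h_{k^*}]$ with $|J|\geq h_{n_k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n_0=0$. We first show that if $(n,n')$ has the form $(n,n+1)$ or $(n_i,n_{i+1})$, then
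\begin{equation}\label{step}
|\psi|\leq C\text{ at each point of $[0,h_{n'}]$ that is not interior to an $n$-block.}
\end{equation}
For $(n,n+1)$ this holds because there are at most $R$ blocks and $R^2$ spacers. The single pair $(0,n_1)$ only affects $C$. By \eqref{add}, it remains to prove the same bound for $n=n_i+\ell<n'=n_{i+1}$. Here all gaps have length $s_n(0)\leq R$. The 1s after the last $n$-block of the prefix $w_{n'-1}$ are part of a gap, so at most $2R$ letters follow the last $n$-block of $w_{n'}$. The values of $\psi$ at the starts of the $n$-blocks form an arithmetic progression. Its first term is $0$, and its last term is bounded because $\psi(h_n)$ and $\psi(h_{n'})$ are. This proves \eqref{step}.

Iterating \eqref{add} and \eqref{step} gives the bound on $\psi$ in (1). A run of $s$ ones lowers $\psi$ by $\alpha s$, which gives the rest of (1).

For (2), let $b$ be the position of a uniformly chosen zero of $w_{n_k}$. Then $b=b_0+\dots+b_{k-1}$, where the $b_i$ are independent and $b_i$ is uniform among the starts of the $n_i$-blocks of $w_{n_{i+1}}$. So $\psi(b)=\sum\psi(b_i)$ is a sum of $k$ independent variables bounded by $C$. If $\kappa_k$ is its mean, then $\E|\psi(b)-\kappa_k|^8\leq Ck^4$. Let $\gamma$ be the length of the run of 1s that follows this zero in $w_{n_k}$. By (1), $\gamma\leq Ck$, and for $i\leq k$ we have $\gamma\leq Ci$ unless $b_0,\dots,b_{i-1}$ are all maximal. That event has probability at most $2^{-i}$, so each moment of $\gamma$ is bounded. By the Cauchy--Schwarz inequality,
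\[\int_0^{h_{n_k}}|\psi-\kappa_k|^4\leq q_{n_k}\E\big[(1+\gamma)(|\psi(b)-\kappa_k|+1+\gamma)^4\big]\leq Ck^2h_{n_k}.\]
The interval $J$ is covered by at most $C|J|/h_{n_k}$ of the $n_k$-blocks of $w_{k^*}$, together with the runs of 1s that follow them. At the start of each such block $|\psi|\leq C\sqrt k$. Each of these runs contributes at most $Ck^5\leq Ch_{n_k}$ to the integral. This proves (2).
\end{proof}

Although $\psi$ is unbounded, its averages are stable.

\begin{lem}\label{stable}
Let $0<a,\theta\leq1$. If $J,J'\subset[0,h_n]$ are intervals of length at least $ah_n$ whose corresponding endpoints differ by at most $\theta h_n$, then
\[|\av{\psi}{J}-\av{\psi}{J'}|\leq C\sqrt\theta/a^2.\]
\end{lem}

\begin{proof}
Let $m_n=\av{\psi}{[0,h_n]}$. It suffices to show that every interval $J\subset[0,h_n]$ satisfies
\begin{equation}\label{holder}
\Big|\int_J(\psi-m_n)\Big|\leq C\sqrt{|J|h_n}.
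\end{equation}
Indeed, the integrals over $J$ and $J'$ are then at most $Ch_n$ in modulus and differ by at most $C\sqrt\theta h_n$, while $|J|^{-1}$ and $|J'|^{-1}$ differ by at most $2\theta/(a^2h_n)$.

By \eqref{add} and \eqref{step}, $|\psi|\leq C(n+1)$ on $[0,h_n]$. This gives \eqref{holder} when $|J|<1$. Let $\beta_n=\sup_{u\leq h_n}|\int_0^u(\psi-m_n)|$. Splitting $w_{n+1}$ into its $n$-blocks and at most $R^2$ spacers, and using $n+1\leq h_n$, we get
\[|m_{n+1}-m_n|\leq C,\qquad\beta_{n+1}\leq\beta_n+Ch_n.\]
Hence $\beta_n\leq Ch_n$.

Suppose $|J|\geq1$, and let $l\leq n$ be largest with $h_l\leq|J|$. Then $|J|\leq Ch_l$, so $J$ meets at most $C$ of the $l$-blocks. On each of them $\psi-m_n$ is a translate of $\psi-m_l$ plus a constant of size at most $C(n-l)$. The rest of $J$ has length at most $\min(|J|,C(n-l))$, and there $|\psi-m_n|\leq C(n-l)+C(l+1)$. So the left side of \eqref{holder} is at most $C(n-l+1)h_l\leq C\sqrt{h_lh_n}$.
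\end{proof}

For a point $x$, let $\xi_n(x)\in\{0,\dots,q_n-1\}$ be the residue modulo $q_n$ of the number of zeros of its name in $[b,0)$, where $b\leq0$ is the start of any $n$-block. This does not depend on $b$. We write $z=(z_1,z_2,z_3,z_4)$ for a point of $X\times Y\times X\times Y$, and give this space the product measure.

\begin{lem}\label{lln}
If $F$ is a Lipschitz function on $(\R/\Z)^4$, then for almost every $z$,
\[\frac1K\sum_{j=1}^KF\Big(\frac{\xi_{n_j}(z_1)}{q_{n_j}},\dots,\frac{\xi_{n_j}(z_4)}{q_{n_j}}\Big)\longrightarrow\int F.\]
\end{lem}

\begin{proof}
Replacing a point by its first visit to $B_0$ at a nonnegative time does not change any $\xi_n$. So we may condition each $z_\nu$ to lie in $B_0$. Then $\xi_n(z_\nu)=\sum_{l<n}a_{l,\nu}q_l$, with independent digits $a_{l,\nu}$ uniform in $\{0,\dots,r_l-1\}$. The mean of the $j$th term tends to $\int F$. For $j'<j$, the $j$th term is within $O(2^{j'-j})$ of a variable independent of the $j'$th. The sum therefore has variance $O(K)$. Convergence follows along the squares by the Borel--Cantelli lemma, and then for all $K$ since $F$ is bounded.
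\end{proof}

We now set up the comparison of two orbits of $T\times S$. Fix a small $\eta>0$ and put
\[\delta=\eta^5,\qquad d=\lceil5\log_2(1/\eta)\rceil.\]
The constants $c,C$ never depend on $\eta$, and we shall impose finitely many smallness conditions on $\eta$ in terms of them. The word ``large'' refers to a bound that depends only on these constants and on $\eta$.

Let $\Lambda_i$ be the least power of two that is at least $6(2R^2)^\ell h_{n_i}$. Then $\Lambda_{i+1}\geq2\Lambda_i$. Given $L$, put $N=\Lambda_L$. For $1\leq i\leq L$, divide $[0,N)$ into intervals of length $\Lambda_i$, called \emph{$i$-cells}. Let $E_i$ be the operator that averages a function over each $i$-cell.

Fix $z$ and a $\delta$-clock $\pi$ on $[0,N]$. Let $\pi_1=\pi_2$ be the identity, and let $\pi_3=\pi_4=\pi$. Define $\varphi_\nu(t)$ to be $\xi_{n_L}(z_\nu)-\alpha t$ plus the length of the part of $[0,t]$ occupied by zeros of the name of $z_\nu$. On any block, $\varphi_\nu$ is a constant plus a translate of the function $\psi$ of the relevant construction. Put
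\[p_\nu(t)=\varphi_\nu(\pi_\nu t)+\alpha\pi_\nu t.\]
This function is $2$-Lipschitz. For $n\leq n_L$, it takes a value in $q_n\Z$ whenever $\pi_\nu t$ is not interior to an $n$-block of $z_\nu$. The linear terms cancel in
\[Z^\pm=(p_1-p_2)\pm(p_3-p_4)=(\varphi_1-\varphi_2)\pm(\varphi_3-\varphi_4)\circ\pi.\]
Finally, for $1\leq i\leq L$ set
\[\chi_i=\min\big(\|Z^+/q_{n_i}\|,\|Z^-/q_{n_i}\|\big),\qquad\zeta_i=\|(Z^++Z^-)/q_{n_i}\|.\]
Note that $\zeta_i$ does not depend on $\pi$.

\begin{defn}
A $k$-cell $I$ is \emph{good} if, for each $\nu$, the interval $\pi_\nu I$ lies in a single $k^*$-block of $z_\nu$, where $k^*=n_k+\lceil\sqrt k\rceil$.
\end{defn}

By Lemma~\ref{size}, if $I$ is a good $k$-cell, then the oscillation of $\varphi_\nu$ on $\pi_\nu I$ and the lengths of the runs of 1s there are at most $Ck$. Moreover, there are numbers $a_\nu$ and $a^\pm$ with
\begin{equation}\label{fourth}
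\av{|\varphi_\nu-a_\nu|^4}{\pi_\nu I}\leq Ck^2,\qquad\av{|Z^\pm-a^\pm|^4}{I}\leq Ck^2.
\end{equation}

The next proposition takes the place of del Junco's comparison of adjacent gaps (see \cite[Section 4]{GKSXZ}). If $\chi_i$ is not small, then one of the four names has a change of gap that the other three cannot cancel.

\begin{prop}\label{forced}
Let $k$ be large, let $I$ be a good $k$-cell, and let $A\subset I$ be an $i$-cell with $\sqrt k\leq i\leq k$. Suppose that $\chi_i\geq\chi$ on $A$, for a number $\chi\geq\eta/4$. Then $A$ contains disjoint intervals $J_1,\dots,J_4$, each a union of $(i-d)$-cells and all of the same length $u_A\geq c\chi|A|$, such that the numbers
\[\Delta_\nu(A)=\av{\varphi_\nu}{\pi_\nu J_1}-\av{\varphi_\nu}{\pi_\nu J_2}-\av{\varphi_\nu}{\pi_\nu J_3}+\av{\varphi_\nu}{\pi_\nu J_4}\]
satisfy $9\alpha/10\leq|\Delta_\nu(A)|\leq C$ for one index $\nu$, and $|\Delta_\nu(A)|\leq\alpha/10$ for the other three.
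\end{prop}

\begin{proof}
Write $n=n_i$, $h=h_n$ and $q=q_n$. The numbers $h$, $q$ and $|A|$ are comparable. Since $h\geq2^{\sqrt k}$ and $k$ is large, the oscillation of $\varphi_\nu$ on $\pi_\nu I$ and the runs of 1s there are at most $\delta h$. In particular, each difference $p_\nu-p_{\nu'}$ varies by at most $C\delta h$ on $A$.

Fix $t_0\in A$. One of the four points $p_\nu(t_0)/q$ of $\R/\Z$ is at distance at least $\chi/6$ from the other three. Otherwise they could be split into two pairs, each of diameter less than $\chi/2$. The pairings $\{12,34\}$ and $\{13,24\}$ give $\|Z^-(t_0)/q\|<\chi$, and the pairing $\{14,23\}$ gives $\|Z^+(t_0)/q\|<\chi$. Let $\nu_0$ be the index of the isolated point. As $\eta$ is small,
\begin{equation}\label{isolated}
\|(p_\nu-p_{\nu_0})/q\|\geq\chi/7\quad\text{on $A$, for }\nu\neq\nu_0.
\end{equation}

The interval $\pi_{\nu_0}A$ has length at least $3h_{n+\ell}$, so it contains an entire $(n+\ell)$-block of $z_{\nu_0}$. By Definition~\ref{sync}(1), this block contains three consecutive $n$-blocks whose two gaps have lengths $s\neq s'$, both at most $\ell R$. Choose $b\in A$ so that the middle block starts at $\pi_{\nu_0}b$. Put $u=\chi q/50\leq h/100$. Let $J_1,\dots,J_4$ be unions of $(i-d)$-cells, of equal length, whose endpoints are within $2\Lambda_{i-d}\leq C\delta h$ of those of
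\[[b-2u,b-u],\quad[b-2u,b-u]+h,\quad[b+u,b+2u],\quad[b+u,b+2u]+h.\]
Since $u\geq c\eta h$ is much larger than $\delta h$, these intervals are disjoint, lie in $A$, and have length at least $c\chi|A|$.

The images of $J_1$ and $J_3$ under $\pi_{\nu_0}$ lie in the first and the second of our three blocks. For $\nu\neq\nu_0$, we use \eqref{isolated} at $b$, where $p_{\nu_0}(b)\in q\Z$. Since $6u<\chi q/7$, the function $p_\nu$ avoids $q\Z$ on $[b-3u,b+3u]$. Hence $\pi_\nu J_1$ and $\pi_\nu J_3$ lie in one and the same $n$-block of $z_\nu$. In all cases these images are at distance at least $u/2$ from the ends of the block that contains them.

Let $e\in\{1,3\}$, and let $g$ be the length of the gap after the $n$-block of $z_\nu$ containing $\pi_\nu J_e$. This gap begins at distance at least $h/2$ from the right end of $\pi_\nu A$, so $g\leq\delta h$. For $t$ in that block,
\[\varphi_\nu(t+h+g)-\varphi_\nu(t)=q-\alpha(h+g).\]
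The endpoints of $\pi_\nu J_{e+1}$ are within $C\delta h$ of those of $\pi_\nu J_e+h+g$, and both intervals lie in the next $n$-block. Lemma~\ref{stable}, with $a=c\eta$ and $\theta=C\eta^5$, gives
\[\big|\av{\varphi_\nu}{\pi_\nu J_{e+1}}-\av{\varphi_\nu}{\pi_\nu J_e}-q+\alpha(h+g)\big|\leq C\sqrt\eta.\]
Subtract the case $e=1$ from the case $e=3$. Up to an error of $C\sqrt\eta\leq\alpha/10$, we find $\Delta_{\nu_0}(A)=\alpha(s-s')$, and $\Delta_\nu(A)=0$ for $\nu\neq\nu_0$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:main}

\begin{thm}\label{main}
Let $T$ and $S$ be synchronous bounded rank-one transformations. There are a finite partition $P$ of $X\times Y$ and $\varepsilon>0$ such that, for infinitely many $N$, the $P$-names of length $N$ of two independent points under $T\times S$ are at $\bar f$-distance greater than $\varepsilon$ with probability at least $3/4$. In particular, if $T\times S$ is ergodic, then it is not loosely Bernoulli.
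\end{thm}

Together with Lemma~\ref{self}, this gives the following.

\begin{cor}\label{square}
If $T$ is a weakly mixing bounded rank-one transformation, for example Chac\'on's transformation, then $T\times T$ is not loosely Bernoulli.
\end{cor}

We need two lemmas. The first shows that the forced fluctuations accumulate. It is important that the lower bound is for the first moment.

\begin{lem}\label{spread}
Let $k$ be large, and let $I$ be a good $k$-cell containing a point $t_*$ with $\sum_{i\leq k}\chi_i(t_*)\geq\eta k$. Then for $Z=Z^+$ or $Z=Z^-$, and for every $a\in\R$,
\[\av{|Z-a|}{I}\geq c\sqrt{\eta k/d}.\]
\end{lem}

\begin{proof}
We regard $I$ as a probability space and construct a test function on it. Discard the indices $i<\sqrt k$ and those with $\chi_i(t_*)<\eta/2$, and then keep the best residue class modulo $d$. This leaves a set $\mathcal I$ with
\[\sum_{i\in\mathcal I}\chi_i(t_*)\geq\eta k/(3d).\]
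For $i\in\mathcal I$, the oscillation of $\chi_i$ on $I$ is at most $Ck2^{-\sqrt k}$. So Proposition~\ref{forced} applies to every $i$-cell $A\subset I$, with $\chi=\chi_i(t_*)/2$.

Write $Z=\sum_\nu\epsilon_\nu\,\varphi_\nu\circ\pi_\nu$ with $\epsilon_\nu=\pm1$. For each such $A$, choose $\sigma_A=\pm1$ so that
\begin{equation}\label{sign}
\sigma_A\sum_\nu\epsilon_\nu\Delta_\nu(A)\geq\alpha/2,
\end{equation}
and put $g_A=\sigma_A(1_{J_1}-1_{J_2}-1_{J_3}+1_{J_4})$. Let $g_i$ be the sum of $g_A$ over the $i$-cells in $I$. Then
\[|g_i|\leq1,\qquad E_{i-d}g_i=g_i,\qquad E_ig_i=0,\qquad E_i(g_i^2)\geq c\chi_i(t_*).\]
Taken in decreasing order of $i\in\mathcal I$, the $g_i$ are martingale differences. At every point their conditional variances add up to at least $V=c_1\eta k/d$, for a constant $0<c_1\leq1$ independent of $\eta$. As $k$ is large, $V\geq1$.

Stop this martingale the first time its modulus exceeds $\sqrt V$, and let $\Psi$ be its final value. Then $\av{\Psi}{I}=0$, $|\Psi|\leq2\sqrt V$, and $\Psi=\sum_{A\in\mathcal A}g_A$ for a family $\mathcal A$ of cells. Let $\tau$ be the probability of stopping. The size of $\Psi$ at the stopping time gives $\av{\Psi^2}{I}\geq\tau V$, and the conditional variances give $\av{\Psi^2}{I}\geq(1-\tau)V$. Hence
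\begin{equation}\label{variance}
\sum_{A\in\mathcal A}\frac{4u_A}{|I|}=\av{\Psi^2}{I}\geq\frac V2.
\end{equation}

We claim that for each $\nu$,
\begin{equation}\label{drift}
\Big|\av{(\varphi_\nu\circ\pi_\nu)\Psi}{I}-\sum_{A\in\mathcal A}\frac{u_A}{|I|}\sigma_A\Delta_\nu(A)\Big|\leq C\delta k.
\end{equation}
For $\nu=1,2$ the left side is zero. For $\nu=3,4$, neither term changes if we replace $\varphi_\nu$ by $f=\varphi_\nu-a_\nu$, and $\av{f^2}{\pi I}\leq Ck$ by \eqref{fourth}. Since $|\Psi|\leq2\sqrt k$, inserting the factor $\pi'$ in the first average changes it by at most $C\delta k$. Put $\rho(J)=\av{\pi'}{J}$. A change of variables gives
\[\av{(f\circ\pi)\pi'\Psi}{I}=\sum_{A\in\mathcal A}\sum_J\frac{u_A}{|I|}\,g_A(J)\,\rho(J)\,\av{f}{\pi J},\]
where $J$ runs over the four intervals attached to $A$, and $g_A(J)=\pm1$ is the value of $g_A$ on $J$. Decompose
\[\rho(J)=1+(\rho(A)-1)+(\rho(J)-\rho(A)).\]
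The first term gives the sum in \eqref{drift}. The second contributes at most $C\delta k$, because $|\Delta_\nu(A)|\leq C$ and $\mathcal I$ has at most $k$ elements. For the third, Jensen's inequality and the orthogonality of martingale increments give
\[\sum_{A,J}\frac{u_A}{|I|}(\rho(J)-\rho(A))^2\leq\sum_{i\in\mathcal I}\av{(E_{i-d}\pi'-E_i\pi')^2}{I}\leq\av{(\pi'-1)^2}{I}\leq\delta^2.\]
The intervals $J$ belonging to a given $i$ are disjoint, so also
\[\sum_{A,J}\frac{u_A}{|I|}\big(\av{f}{\pi J}\big)^2\leq Ck\av{f^2}{\pi I}\leq Ck^2.\]
The Cauchy--Schwarz inequality now proves \eqref{drift}.

Combining \eqref{sign}, \eqref{variance} and \eqref{drift}, we obtain
\[2\sqrt V\av{|Z-a|}{I}\geq\av{Z\Psi}{I}\geq\frac{\alpha V}{16}-C\delta k\geq\frac{\alpha V}{20},\]
since $\delta=\eta^5$ is much smaller than $\eta/d$.
\end{proof}

The second lemma turns this spread into information about a single, much lower, scale. For large $j$, let $k(j)$ be the largest power of two not exceeding $\sqrt\eta\,q_{n_j}^2$. This is increasing in $j$, and $k(j)>2j$. Put
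\[H_j=\chi_j-100\eta\,(\zeta_j-\tfrac18).\]

\begin{lem}\label{digit}
Let $j$ be large and $k=k(j)\leq L$. If $I$ is a good $k$-cell containing a point $t_*$ with $\sum_{i\leq k}\chi_i(t_*)\geq\eta k$, then $\av{H_j}{I}\geq0$.
\end{lem}

\begin{proof}
Write $q=q_{n_j}$. Let $G\subset I$ be the set where both $|Z^+-a^+|$ and $|Z^--a^-|$ are at most $q/100$. By \eqref{fourth}, $I\setminus G$ has relative measure at most $Ck^2/q^4\leq C\eta$.

\begin{case}
Suppose $\|(a^++a^-)/q\|\leq1/10$. Then $\zeta_j\leq0.12$ on $G$. So $\av{\zeta_j}{I}\leq1/8$ for small $\eta$, and the conclusion follows.
\end{case}

\begin{case}
Suppose $\|(a^++a^-)/q\|>1/10$. The two signs play the same role, so we may assume $\|a^+/q\|>1/20$. Let $a\in q\Z$ be nearest to $a^-$. On $G$ we have $\|Z^+/q\|\geq1/25$ and $|Z^--a|\leq0.51q$, and therefore
\[\chi_j\geq\frac2{25}\|Z^-/q\|\geq\frac{|Z^--a|}{25q}.\]
By \eqref{fourth} and H\"older's inequality,
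\[\av{|Z^--a|1_{I\setminus G}}{I}\leq C\eta q+C\sqrt k\,\eta^{3/4}\leq C\eta q.\]
Since $k>\sqrt\eta\,q^2/2$, Lemma~\ref{spread} yields
\[\av{\chi_j}{I}\geq c\,\eta^{3/4}d^{-1/2}-C\eta\geq100\eta\]
for small $\eta$. As $\zeta_j\leq1/2$, the conclusion follows.\qedhere
\end{case}
\end{proof}

We now fix $\eta<1/300$ small enough for all of the above.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $z$ at random and, independently, choose $t$ uniformly in $[0,N)$. The clock is allowed to depend on $z$.

\begin{clm}\label{claim}
There is a power of two $K_0$ with the following property. For every power of two $L\geq K_0$ and every measurable assignment of a $\delta$-clock on $[0,\Lambda_L]$ to each $z$, we have $\sum_{j\leq K_0}\chi_j(t)\geq\eta K_0$ with probability at least $7/8$.
\end{clm}

Let $\chi^\circ_j$ be defined like $\chi_j$, but with the identity in place of $\pi$. Call $j\in(K_0/2,L]$ \emph{low} if $k(j)\leq L$, and \emph{high} otherwise. For low $j$ put $U_j=H_j-E_{k(j)}H_j$. Consider the following conditions, where $K$ ranges over all powers of two in $[K_0,L]$ and all functions are evaluated at $t$.
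\begin{enumerate}
\item[(a)] The $K$-cell containing $t$ is good.
\item[(b)] For every interval of integers $\mathcal J\subset[1,K]$,
\[\sum_{j\in\mathcal J}(\zeta_j-\tfrac14)\geq-\eta K\quad\text{and}\quad\sum_{j\in\mathcal J}(\chi^\circ_j-\tfrac16)\geq-\eta K.\]
\item[(c)] $\sum_{j\text{ high}}|\chi_j-\chi^\circ_j|\leq\eta K_0$.
\item[(d)] The sum of $U_j$ over the low $j\in(K/2,K]$ is at least $-\eta K$.
\end{enumerate}
We show that each condition fails with probability tending to $0$ as $K_0\to\infty$, uniformly in $L$ and in the clocks.

If the $k$-cell containing $t$ is not good, then for some $\nu$ the time $\pi_\nu t$ lies outside the $k^*$-blocks of $z_\nu$, or within $2\Lambda_k$ of an end of one. By \eqref{basic}, a fixed time has this property with probability at most $C\Lambda_k/h_{k^*}\leq C2^{-\sqrt k}$. Given $z$, the density of $\pi_\nu t$ on $[0,N]$ is at most $2/N$. So the cell fails to be good with probability at most $C/k$, and (a) fails with probability at most $C/K_0$.

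Condition (b) does not involve $\pi$. Replacing $t$ by $\lfloor t\rfloor$ changes its sums by at most $C$, and the image of $z$ at time $\lfloor t\rfloor$ again has the product distribution. We apply Lemma~\ref{lln} to the functions
\[\|2(\theta_1-\theta_2)\|\quad\text{and}\quad\min_\pm\|(\theta_1-\theta_2)\pm(\theta_3-\theta_4)\|,\]
whose integrals are $1/4$ and $1/6$. Almost surely, the largest modulus among the first $K$ centered partial sums is $o(K)$. This gives (b).

For high $j$ we have $q_{n_j}>\sqrt L$. Hence the sum in (c) is at most
\[\frac2{\sqrt L}\sum_{\nu=3,4}|\varphi_\nu(\pi t)-\varphi_\nu(t)|.\]
When the $L$-cell $[0,N)$ is good, the mean of this over $t$ is at most $C$, by \eqref{fourth}. So (c) fails with probability at most $C/(\eta K_0)$.

For (d), let $j'<j$ be low indices in $(K/2,K]$, and put $k'=k(j')>K$. Since $E_{k'}U_{j'}=0$ and $E_{k(j)}H_j$ is constant on $k'$-cells,
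\[\E(U_jU_{j'})=\E\big((H_j-E_{k'}H_j)U_{j'}\big).\]
Now $|H_j|\leq1$, and $H_j$ is a function of $(Z^+,Z^-)$ with Lipschitz constant at most $C/q_{n_j}$. On a good $k'$-cell, \eqref{fourth} bounds the mean of $|H_j-E_{k'}H_j|$ by $C\sqrt{k'}/q_{n_j}\leq C2^{j'-j}$. The other cells have probability at most $C/K$. Thus
\[|\E(U_jU_{j'})|\leq C2^{j'-j}+C/K,\]
and the sum in (d) has second moment at most $CK$. By Chebyshev's inequality, summed over the powers of two $K\geq K_0$, condition (d) fails with probability at most $C/(\eta^2K_0)$.

Choose $K_0$ so large that (a)--(d) hold with probability at least $7/8$ and that Lemma~\ref{digit} applies to all $j>K_0/2$. At a point where (a)--(d) hold, we prove
\begin{equation}\label{descent}
\sum_{j\leq K}\chi_j(t)\geq\eta K
\end{equation}
by downward induction on the powers of two $K\in[K_0,L]$. Let $j\in(K/2,K]$ be low; there is no such $j$ when $K=L$. Then $k(j)$ is a power of two in $(K,L]$, so \eqref{descent} is known for $k(j)$. By (a) and Lemma~\ref{digit}, $E_{k(j)}H_j(t)\geq0$. By (d), the sum of $H_j(t)$ over these $j$ is at least $-\eta K$. The high indices in $(K/2,K]$ form an interval, and $H_j\geq\chi_j-1/6$. By (b) and (c), the sum of $H_j(t)$ over them is at least $-2\eta K$. Using (b) once more,
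\begin{align*}
\sum_{K/2<j\leq K}\chi_j&=\sum_{K/2<j\leq K}H_j+100\eta\sum_{K/2<j\leq K}(\zeta_j-\tfrac18)\\
&\geq-3\eta K+100\eta\Big(\frac K{16}-\eta K\Big)\geq\eta K.
\end{align*}
This proves \eqref{descent}, and with it Claim~\ref{claim}.

Put $m=n_{K_0}$ and $\varepsilon=\delta/64$. Partition each of $X$ and $Y$ according to the value of $\xi_m$ and the letter in position $0$, and let $P$ be the product partition. Let $L\geq K_0$ be a power of two and $N=\Lambda_L$. Let $D$ be the set of $z$ for which the $P$-names of length $N$ of $(z_1,z_2)$ and $(z_3,z_4)$ are at $\bar f$-distance at most $\varepsilon$. For $z\in D$, choose a clock by Lemma~\ref{clock}, depending only on these two names. For other $z$, take the identity.

If $z\in D$ and $t$ lies in one of the unit intervals given by Lemma~\ref{clock}, then
\[p_1(t)\equiv p_3(t)\quad\text{and}\quad p_2(t)\equiv p_4(t)\pmod{q_m}.\]
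So $Z^-(t)\in q_m\Z$, and $\chi_j(t)=0$ for all $j\leq K_0$. These intervals fill at least half of $[0,N)$. By Claim~\ref{claim}, $D$ has probability at most $1/4$.
\end{proof}

\begin{rmk}
The bound on the cuts cannot be dropped from Corollary~\ref{square}. Katok's example has a loosely Bernoulli square and puts at most one spacer on each subcolumn, but its cuts grow rapidly \cite{Ge81}.
\end{rmk}

\begin{rmk}
The proof uses finiteness of the measure through \eqref{basic}. It does not cover the partially bounded transformations of \cite{GKSXZ}. In particular, we do not know whether the square of the infinite Chac\'on transformation induces loosely Bernoulli transformations on sets of finite measure.
\end{rmk}

\section{Products with the inverse and with other transformations}\label{S:inv}

Since Theorem~\ref{main} does not require the two factors to be isomorphic, it also applies to the commensurable pairs that arise in the isomorphism problem.

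\begin{thm}\label{inverse}
Let $T$ be a weakly mixing bounded rank-one transformation.
\begin{enumerate}
\item The product $T\times T^{-1}$ is not loosely Bernoulli.
\item If $S$ is bounded and commensurable with $T$, and both have trivial centralizer, then $T\times S$ is not loosely Bernoulli.
\end{enumerate}
\end{thm}

\begin{proof}
Both products are ergodic because $T$ is weakly mixing. Part (2) follows from Lemma~\ref{trivial} and Theorem~\ref{main}.

For (1), let $S$ be the construction obtained by reversing $(s_n(0),\dots,s_n(r_n-2))$ and keeping $s_n(r_n-1)$, for every $n$. It is bounded and commensurable with $T$. Once the spacers on the last subcolumns are postponed to later stages, the words of $S$ are the reversals of those of $T$. Hence $S$ is isomorphic to $T^{-1}$; see \cite[Sections 2.3 and 6]{GKSXZ}. For $n'\geq n$, the gaps between the $n$-blocks of $w_{n'}$ are the same for $S$ as for $T$, in the opposite order. So the integers $\ell$ and $n_i$ of Lemma~\ref{self} serve for both constructions, and Theorem~\ref{main} applies.
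\end{proof}

For the last statement we use the following known facts. The class of zero-entropy loosely Bernoulli transformations is closed under factors, ergodic finite extensions and Kakutani equivalence \cite{ORW82}. It contains all ergodic transformations of finite rank or of local rank one \cite{ORW82,Fer84}.

\begin{cor}
Let $T$ be a weakly mixing bounded rank-one transformation and let $k\geq2$. Neither the $k$-fold Cartesian power of $T$ nor its symmetric factor is loosely Bernoulli. No transformation induced by either of them has finite rank or local rank one.
\end{cor}

\begin{proof}
The $k$-fold power has $T\times T$ as a factor, and it is an ergodic $k!$-point extension of its symmetric factor. Apply Corollary~\ref{square} and the facts above.
\end{proof}

\end{document}
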